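\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\eps}{\varepsilon}

\title{Knottedness is in $\NP$, by rounding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short, unconditional proof that knottedness is in $\NP$.  The
certificate is a flat $\SO(3)$ connection on the double of the knot exterior,
rounded to a linear number of binary digits.  Kronheimer and Mrowka's work
supplies such a connection for every non-trivial knot.  For the unknot,
Haken's normal disk and the triangle inequality rule out even an approximate
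one.  The proof uses no number theory, algebraic geometry, or algorithms for
hierarchies.
\end{abstract}

\section{Introduction}

How hard is it to tell whether a tame knot $K$ is the unknot?  Haken
\cite{Haken} proved that the question is decidable.  Hass, Lagarias, and
Pippenger \cite{HLP} extracted from his method a short certificate for every
trivial knot, so that unknottedness is in $\NP$.  Kuperberg \cite{Kuperberg}
found a certificate for every non-trivial knot, which is short if the
generalized Riemann hypothesis (GRH) holds.  We give a simpler proof of
Kuperberg's theorem, in which GRH plays no part.

\begin{theorem}\label{th:main}
Suppose that a knot $K \subset S^3$ is given by a knot diagram, or that its
complement is given by a generalized triangulation or an incomplete Heegaard
diagram.  Then the problem of deciding whether $K$ is non-trivial is in $\NP$.
\end{theorem}

Kuperberg starts with an $\SU(2)$ representation of the knot group, and the
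work in his proof lies in turning it into an exact representation over a small
finite field.  Our observation is that the certificate need not be exact.  The
metric on $\SU(2)$ is bi-invariant, so rounding errors at worst add up when
group elements are multiplied.  The unknot bounds a disk of at most
exponential area.  Exponentially small errors are therefore still small when
summed over that disk, and polynomially many digits are enough.

In more detail, let $Y$ be the double of the exterior of $K$, triangulated.
The certificate puts a unit quaternion on each edge of $Y$, so that the
product around each triangle is very close to $\pm 1$, and so that these signs
represent a non-zero class in $H^2(Y;\Z/2)$.  If $K$ is knotted, then $Y$ is
irreducible, and a theorem of Kronheimer and Mrowka gives a solution with no
error, which we round.  If $K$ is the unknot, then $Y = S^2 \times S^1$, and
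the signs multiply to $-1$ over a sphere of at most exponential area.  But if
the errors are small enough, then the signs over such a sphere must multiply
to $+1$.

Besides standard facts about 3-manifolds and their triangulations, we quote
two results: Theorem~\ref{th:haken} of Haken and Theorem~\ref{th:km} of
Kronheimer and Mrowka.  Both are existence statements that say nothing about
size or running time.  The estimates of area and of rounding error are proved
in full.

\subsection{Related work}

The closest earlier work is Kuperberg's \cite{Kuperberg}, from which we take
the idea of making a certificate out of a representation provided by gauge
theory.  He uses a theorem of Kronheimer and Mrowka \cite{KM:dehn} that builds
on the paper \cite{KM:P} that we quote.  This input is deep, and we do not
simplify it.  What we remove is the rest of his argument: Koiran's degree and
height bounds for solutions of polynomial systems \cite{Koiran}, the effective
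Chebotarev theorem \cite{LO}, and GRH.  Section~\ref{s:geometry} takes their
place.

Theorem~\ref{th:main} is already known without GRH.  Following an announcement
by Agol in 2002, Lackenby \cite{Lackenby:norm} proved it by certifying sutured
manifold hierarchies, and he has recently given a second proof using
hierarchies with boundary patterns \cite{Lackenby:hier}.  These proofs avoid
gauge theory and establish more, but they are long, since the verifier must
cut a manifold along a succession of exponentially large surfaces.  Our
verifier never sees a surface.  Baldwin and Sivek \cite{BS} showed that
Kuperberg's argument needs only the quasi-Riemann hypothesis for Dedekind zeta
functions, of which Cureton and Thorner have announced a proof.  That route
keeps every step of the original argument.  We also mention that Meesum and
Prathamesh \cite{MP} treat the $\SU(2)$ equations over $\R$, by quantifier
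elimination, to decide knottedness in exponential time, and that a preprint of
Musick \cite{Musick} claims a polynomial-time algorithm.  We use none of these
results.

The tools in Section~\ref{s:geometry} are old.  The counting in
Lemma~\ref{l:area} is that of Hass, Lagarias, and Pippenger \cite[\S6]{HLP}.
Lemma~\ref{l:sphere} is van Kampen's lemma with an error term.  It is a
discrete case of the principle that a bundle with small curvature on a sphere
of bounded area is trivial, familiar from Gromov's K-area \cite{Gromov} and
from lattice gauge theory \cite{Luscher}.  As far as we know, the new point is
that these two facts together make a numerical certificate of knottedness
sound.

\section{Complexity classes}

A decision problem is in $\NP$ if there is a polynomial-time algorithm, the
\emph{verifier}, which reads an input and a \emph{certificate} of polynomial
length, and which has two properties.  It is \emph{complete}: if the answer is
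yes, then it accepts some certificate.  It is \emph{sound}: if the answer is
no, then it accepts none.  A problem is in $\coNP$ if its negation is in
$\NP$.  Thus Theorem~\ref{th:main} and \cite{HLP} together place unknottedness
in $\NP \cap \coNP$.

It is easy to check that a string encodes a knot diagram.  When the input is a
triangulation or a Heegaard diagram, we follow \cite{Kuperberg} and take it as
a promise that the input describes a knot complement.

\section{Geometry}
\label{s:geometry}

Triangulations in this section are simplicial.  We also assume that the
boundary of a triangulated manifold $M$ is a full subcomplex, as it is after
one barycentric subdivision.  Then the \emph{double} of $M$, formed by gluing
two copies of $M$ by the identity map of $\partial M$, is simplicial too.

\subsection{Normal surfaces}

Let $M$ be a compact 3-manifold with $t$ tetrahedra.  A properly embedded
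surface in $M$ is \emph{normal} if it meets each tetrahedron in a disjoint
union of the standard triangles and quadrilaterals.  There are seven types of
these \emph{elementary disks} in each tetrahedron, and counting the disks of
each type gives a vector $x \in \Z_{\ge 0}^{7t}$.  The disks on the two sides
of an interior face must meet it in the same arcs.  So $x$ satisfies the
\emph{matching equations}, each of which has the form
\[ x_i + x_j - x_k - x_l = 0 \]
with four distinct indices.  The surface is \emph{fundamental} if $x$ is not
the sum of two non-zero solutions in $\Z_{\ge 0}^{7t}$.

\begin{theorem}[Haken \cite{Haken}; see {\cite[\S5]{HLP}}]\label{th:haken}
Every triangulated solid torus has a meridian disk which is a fundamental
normal surface.
\end{theorem}

\begin{lemma}\label{l:area}
Let $M$ be a solid torus with $t$ tetrahedra, and let $Y \cong S^2 \times S^1$
be its double.  Then the non-zero element of $H_2(Y;\Z/2)$ is represented by a
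simplicial map $f:S \to Y$, where $S$ is a 2-sphere with at most $2^{14t}$
triangles.
\end{lemma}

\begin{proof}
Let $n = 7t$.  The non-negative real solutions of the matching equations form
a pointed polyhedral cone in $\R^n$.  Consider an extreme ray, with exactly
$s$ non-zero coordinates.  The matching equations restricted to those
coordinates have rank $s-1$.  By Cramer's rule, the ray contains a non-zero
integer vector whose non-zero entries are, up to sign, $(s-1) \times (s-1)$
minors of the equations.  Each row has Euclidean length at most $2$, so these
entries are at most $2^{n-1}$ by Hadamard's inequality.

Let $D$ be the disk in Theorem~\ref{th:haken} and let $x$ be its vector.  By
Carath\'eodory's theorem, $x = \sum_i c_i r_i$ with $c_i \ge 0$, where the
$r_i$ are at most $n$ of the integer vectors just found.  Every $c_i$ is at
most $1$, since otherwise $x = r_i + (x - r_i)$ would show that $D$ is not
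fundamental.  Hence $D$ has at most $n^2 2^{n-1}$ elementary disks.

Split each quadrilateral of $D$ along a diagonal, and let $S \subset Y$ be the
double of $D$.  This is a sphere with at most
\[ 4 n^2 2^{n-1} \le 2^{2n} = 2^{14t} \]
triangles, using $n \ge 7$.  It is non-zero in $H_2(Y;\Z/2)$, because a core
circle of $M$ crosses it once.  Each vertex of $S$ lies on an edge of $Y$; let
$f$ send it to one end of that edge.  If a simplex of $S$ lies in a simplex
$\tau$ of $Y$, then $f$ sends its vertices to vertices of $\tau$.  So $f$
extends to a simplicial map, which is homotopic to the inclusion along
straight lines.
\end{proof}

\subsection{Almost flat connections}

We identify $\SU(2)$ with the unit quaternions, with the Euclidean distance.
Left multiplication, right multiplication, and inversion are isometries.
Changing one factor at a time, we obtain
\begin{equation}\label{e:add}
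|g_1 g_2 \cdots g_k - h_1 h_2 \cdots h_k| \le \sum_{i=1}^k |g_i - h_i|
\end{equation}
for all $g_i, h_i \in \SU(2)$.  We write the values of mod 2 cochains
multiplicatively, in the center $\{\pm 1\}$ of $\SU(2)$.

A \emph{connection} $g$ on a simplicial complex $X$ assigns an element
$g_{ab} \in \SU(2)$ to each oriented edge $ab$, with $g_{ba} = g_{ab}^{-1}$.
The \emph{holonomy} $g(\gamma)$ of an edge loop $\gamma$ is the product of
these elements along $\gamma$.  Moving the base point conjugates the holonomy
and reversing the loop inverts it, so neither changes its distance from $1$ or
from $-1$.  Given a 2-cocycle $w$ on $X$ with values in $\{\pm 1\}$, we say
that $g$ is \emph{$(w,\eps)$-flat} if
\[ |g(\partial \Delta) - w(\Delta)| \le \eps \]
for every triangle $\Delta$ of $X$.

\begin{lemma}\label{l:sphere}
Let $g$ be a $(w,\eps)$-flat connection on $X$, and let $f:S \to X$ be a
simplicial map from a 2-sphere with $N$ triangles.  If $w$ takes the value
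$-1$ on $f_*[S]$, then $N\eps \ge 2$.
\end{lemma}

\begin{proof}
Pull back $g$ and $w$ to $S$, assigning $1$ to every edge and triangle that
$f$ collapses.  A collapsed triangle has holonomy exactly $1$, so the pullback
is still $(w,\eps)$-flat.  We may thus assume that $X = S$ and that
$\prod_\Delta w(\Delta) = -1$.

Cut $S$ open along a spanning tree of its 1-skeleton.  The result is a polygon
$P$, divided into $N$ triangles by diagonals.  We claim that if $Q \subseteq
P$ is a polygon made of $k$ of these triangles, then
\[ \Bigl| g(\partial Q) - \prod_{\Delta \subseteq Q} w(\Delta) \Bigr|
    \le k\eps. \]
For $k = 1$ this is the hypothesis.  For $k > 1$, a diagonal divides $Q$ into
two smaller polygons $Q_1$ and $Q_2$.  With the base point at one end of the
diagonal, $g(\partial Q) = g(\partial Q_1)\,g(\partial Q_2)$, and the claim
follows from \eqref{e:add} by induction.

The loop $\partial P$ runs around a tree in $S$, so its factors cancel and
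$g(\partial P) = 1$.  The claim for $Q = P$ then reads $|1-(-1)| \le N\eps$.
\end{proof}

To round a connection without leaving $\SU(2)$, we use stereographic
coordinates.  For an imaginary quaternion $u \in \R^3$, let
\[ q(u) = (1+u)(1-u)^{-1} = 2(1-u)^{-1} - 1. \]
This is a unit quaternion, and it is rational when $u$ is.

\begin{lemma}\label{l:round}
Let $m \ge 0$ be an integer, and suppose that $h \in \SU(2)$ has non-negative
real part.  Then there is a vector $u \in [-1,1]^3$ with coordinates in
$2^{-m}\Z$ such that $|q(u) - h| \le 2^{1-m}$.
\end{lemma}

\begin{proof}
We have $h = q(v)$, where $v = \operatorname{Im} h/(1 + \operatorname{Re} h)$
has length at most $1$.  Round each coordinate of $v$ to a nearest multiple of
$2^{-m}$ to get $u$, so that $|u - v| \le 2^{-m}$.  Then
\[ q(u) - q(v) = 2(1-u)^{-1}(u-v)(1-v)^{-1}, \]
and both $|1-u|$ and $|1-v|$ are at least $1$.
\end{proof}

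\section{The algorithm}

\subsection{Description of input}
\label{s:input}

The verifier begins by converting its input to a simplicial triangulation of
the \emph{exterior} $M$ of $K$, the complement of an open regular
neighborhood.  The conversions are routine and take polynomial time.

A knot diagram with $\ell$ crossings gives a triangulation of $M$ with
$O(\ell)$ tetrahedra \cite[\S7]{HLP}.  A generalized triangulation becomes
simplicial after two barycentric subdivisions.  If it has an ideal vertex in
place of a boundary torus, we subdivide again and delete the open star of that
vertex.  An incomplete Heegaard diagram is a cellulated surface $H$ with two
families of circles in its 1-skeleton.  We triangulate $H \times [0,1]$,
attach 2-handles along one family in $H \times \{0\}$ and the other in
$H \times \{1\}$, and cone off every boundary sphere.

In each case, one more barycentric subdivision makes $\partial M$ full.  The
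final number $t$ of tetrahedra in $M$ is linear in the number of crossings,
tetrahedra, or cells of the input.

\subsection{Proof of the main result}

Let $Y$ be a connected simplicial complex and let $\rho:\pi_1(Y) \to \SO(3)$
be a homomorphism.  We recall the combinatorial description of the
Stiefel--Whitney class $w_2(\rho)$.  A spanning tree of $Y$ turns each
oriented edge into an element of $\pi_1(Y)$.  So $\rho$ labels the edges by
elements of $\SO(3) = \SU(2)/\{\pm 1\}$, with trivial product around each
triangle.  Lift the labels in any way to a connection $g$.  Then
$w(\Delta) = g(\partial \Delta)$ takes values in $\{\pm 1\}$, and $w$ is a
cocycle representing $w_2(\rho)$.  By construction, $g$ is $(w,0)$-flat.

A 3-manifold is \emph{irreducible} if every tame 2-sphere in it bounds a ball.
In particular, $S^2 \times S^1$ is not irreducible.

\begin{theorem}[Kronheimer--Mrowka {\cite[Thm.~3]{KM:P}}]\label{th:km}
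Let $Y$ be a closed, connected, orientable, irreducible 3-manifold.  Then
every class in $H^2(Y;\Z/2)$ equals $w_2(\rho)$ for some homomorphism
$\rho:\pi_1(Y) \to \SO(3)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $M$ and $t$ be as in Section~\ref{s:input}, let $Y$ be the double of $M$,
and set
\[ \eps = 2^{-14t}, \qquad m = 14t + 3. \]
Fix an orientation of each edge of $Y$.  The certificate consists of a sign
$w(\Delta)$ for each triangle $\Delta$ of $Y$, and a vector
$u_e \in [-1,1]^3$ with coordinates in $2^{-m}\Z$ for each edge $e$.  The
verifier accepts if
\begin{enumerate}
\item[(a)] $w$ is a cocycle and is not a coboundary, and
\item[(b)] the connection $g_e = q(u_e)$ is $(w,\eps)$-flat.
\end{enumerate}
The certificate has $O(t^2)$ bits.  Condition (a) is checked by Gaussian
elimination over $\Z/2$.  Condition (b) is checked exactly, by comparing
$|g(\partial \Delta) - w(\Delta)|^2$ with $\eps^2$.  For each triangle, this
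takes a bounded number of operations on rational numbers with $O(t)$ bits.  So
the verifier runs in polynomial time.

\emph{Soundness.}  Suppose that $K$ is the unknot and that the verifier
accepts.  Then $M$ is a solid torus, and Lemma~\ref{l:area} gives a sphere
$f:S \to Y$ with $N \le 2^{14t}$ triangles that generates $H_2(Y;\Z/2)$.  By
(a), $w$ takes the value $-1$ on this generator.  By (b) and
Lemma~\ref{l:sphere},
\[ 2 \le N\eps \le 1, \]
which is a contradiction.

\emph{Completeness.}  Suppose that $K$ is knotted.  We recall why $Y$ is
irreducible.  The exterior $M$ is irreducible by Alexander's theorem.  The
torus $T = \partial M$ is incompressible in $M$, since the boundary of a
compressing disk would be a longitude and $K$ would bound a disk.  Now isotope
a given sphere in $Y$ to meet $T$ transversely in as few circles as possible.
If there are any, then an innermost disk of the sphere, together with a disk
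in $T$, bounds a ball in one copy of $M$, and pushing across that ball removes
a circle.  So the sphere lies in one copy of $M$, where it bounds a ball.

Since $Y$ retracts onto $M$, Poincar\'e duality gives
\[ H^2(Y;\Z/2) \cong H_1(Y;\Z/2) \ne 0. \]
By Theorem~\ref{th:km}, there is a homomorphism $\rho:\pi_1(Y) \to \SO(3)$
with $w_2(\rho) \ne 0$.  Lift its edge labels to a connection $h$, choosing
each lift to have non-negative real part.  Then $h$ is $(w,0)$-flat for a
cocycle $w$ that satisfies (a).  Apply Lemma~\ref{l:round} to each $h_e$ to
obtain $u_e$.  By \eqref{e:add}, replacing $h_e$ by $q(u_e)$ moves the
holonomy of each triangle by at most $3 \cdot 2^{1-m} < \eps$.  So (b) holds
as well, and the verifier accepts.
\end{proof}

\section{Bounds and open problems}

The proof gives an explicit bound.  A non-trivial knot with $\ell$ crossings,
or with a complement made of $\ell$ tetrahedra, has a certificate of
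$O(\ell^2)$ bits.  On the other hand, our certificate does not describe a
finite quotient of the knot group, so it says nothing about the sizes of such
quotients, which are also estimated in \cite{Kuperberg,BS}.

The argument depends on the compactness of $\SU(2)$ through \eqref{e:add}.  In
$\SL(2,\C)$, conjugation by a word of exponential length can magnify an error
by a doubly exponential factor.  For this reason, rounding does not directly
apply to the $\SL(2,\C)$ representations that Zentner \cite{Zentner} uses to
place 3-sphere recognition in $\coNP$ under GRH.  Is there a numerical
certificate for that problem too?

Finally, Theorem~\ref{th:km} provides more than we use.  Completeness requires
only a connection whose error is exponentially small, and
Lemma~\ref{l:sphere} holds with the same proof for $\mathrm{U}(d)$ with the
operator norm.  Can such a connection, with $d$ polynomial in $t$, be
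constructed for every non-trivial knot without gauge theory?

\end{document}
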